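\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Galois groups of Misiurewicz polynomials]{Galois groups and irreducibility of Misiurewicz polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

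\begin{abstract}
Let $d$ be a prime power. The Misiurewicz polynomial $G_{d,m,n}(c)$ vanishes at the parameters $c$ for which the critical point of $z^d+c$ has preperiod $m\geq2$ and period $n$. For a set of types $(m,n)$ of density one, containing an explicit range, we show that the Galois groups of its natural factors contain the commutator subgroup of the wreath product $\mu_{d-1}\wr S_D$ in which they lie. In particular, these factors stay irreducible over the maximal solvable extension of $\Q$. We also show that $G_{d,m,n}(c)$ is irreducible over $\Q$ for all but finitely many triples with $d$ prime and $(d,m)\neq(2,2)$, and that $G_{2,2,n}(c)$ has at most two irreducible factors for large $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$ and $f_c(z)=z^d+c$. The orbit of the critical point $0$ is given by the polynomials $a_j(c)=f_c^j(0)\in\Z[c]$. When this orbit is finite, $f_c$ is \textbf{post-critically finite} (\textbf{PCF}). Its \textbf{type} is then the pair $(m,n)$, where $m$ is the least index for which $a_m(c)$ is periodic and $n$ is the exact period. If $m\neq0$, then $m\geq2$, and $c$ is called a \textbf{Misiurewicz point}. Such a point is an algebraic integer. The numbers $a_{m+n-1}(c)$ and $a_{m-1}(c)$ are then distinct and have the same $d$th power, so we can sort Misiurewicz points by their ratio.

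\begin{definition}
Let $\zeta\neq1$ be a $d$th root of unity, and let $\Omega$ be the set of Misiurewicz points $x$ of type $(m,n)$ with $a_{m+n-1}(x)=\zeta a_{m-1}(x)$. The \textbf{Misiurewicz polynomials} are
$$G^\zeta_{d,m,n}(c)=\prod_{x\in\Omega}(c-x)\in\Z[\zeta][c],\qquad G_{d,m,n}(c)=\prod_{\zeta\neq1}G^\zeta_{d,m,n}(c)\in\Z[c].$$
\end{definition}

These are the polynomials of \cite{BG} and \cite{G2}, respectively. Let $\mu=\mu_{d-1}$ be the group of $(d-1)$th roots of unity. Since $a_j(\omega c)=\omega a_j(c)$ for $\omega\in\mu$, we have $G^\zeta_{d,m,n}(c)=H^\zeta_{d,m,n}(c^{d-1})$ for a polynomial $H^\zeta_{d,m,n}$, whose degree we call $D$. Milnor \cite{Milnor} raised the question of the irreducibility of $H^\zeta_{d,m,n}$. The following stronger form is studied in \cite{G2,BG}.

\begin{question}\label{q:irr}
Is $G^\zeta_{d,m,n}(c)$ irreducible over $\Q(\zeta)$? Equivalently, when $d$ is prime, is $G_{d,m,n}(c)$ irreducible over $\Q$?
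\end{question}

Irreducibility says that the Galois group is transitive. Over $\Q(\zeta,\mu)$ this group commutes with the action of $\mu$ on $\Omega$, so it lies in the wreath product $W=\mu^D\rtimes S_D$. For $D\geq5$, the commutator subgroup of $W$ is the perfect group
$$W'=\{(\omega_i)\in\mu^D:\textstyle\prod_i\omega_i=1\}\rtimes A_D,$$
which has index $2(d-1)$. Thus one can ask for much more than transitivity.

\begin{question}\label{q:gal}
Does the Galois group of $G^\zeta_{d,m,n}(c)$ over $\Q(\zeta,\mu)$ contain $W'$?
\end{question}

Published results on Question \ref{q:irr} concern small periods. Goksel \cite{G1} proved that $G_{d,m,1}$ is irreducible for prime $d$, and that $G_{2,m,2}$ is irreducible. Buff, Epstein and Koch \cite{BEK} proved that $H^\zeta_{d,m,n}$ is irreducible when $d$ is a prime power and $n\leq2$, and when $d\in\{2,8\}$ and $n=3$. Benedetto and Goksel \cite{BG} treated $G^\zeta_{d,m,1}$ for prime powers $d$. For general $n$ and prime $d$, Goksel \cite[Theorem 1.4]{G2} bounded the number of irreducible factors of $G_{d,m,n}$ by the number of irreducible factors modulo $d$ of the Gleason polynomial of period $n$. This settles $G_{3,m,2}$, but the bound grows exponentially with $n$. Question \ref{q:gal} is the analogue of a conjecture for periodic critical points in degree $2$, stated in \cite{Sch}.

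Our main result addresses Question \ref{q:gal} in every prime power degree.

\begin{theorem}\label{main}
Let $d$ be a prime power and $\zeta\neq1$ a $d$th root of unity. Consider the types $(m,n)$ with
\begin{equation}\label{range}
n\geq3,\qquad n\nmid m-1,\qquad d^{m-2}\geq3(n+4)\log(3d),
\end{equation}
and put $g=\gcd(n,m-1)$.
\begin{itemize}
\item[(a)] If $g=1$, the Galois group of $G^\zeta_{d,m,n}(c)$ over $\Q(\zeta,\mu)$ contains $W'$.
\item[(b)] For each fixed value of $g$, the same is true for all but finitely many of these types.
\end{itemize}
\end{theorem}

Let $\Q^{\mathrm{solv}}$ be the maximal solvable extension of $\Q$.

\begin{corollary}
Let $d$ be a prime power. For each $n\geq3$ and all sufficiently large $m\not\equiv1\pmod n$, the Galois group of $G^\zeta_{d,m,n}(c)$ over $\Q^{\mathrm{solv}}$ is exactly $W'$. The same holds for a set of pairs $(m,n)$ of natural density one. In all these cases $G^\zeta_{d,m,n}(c)$ is irreducible over $\Q^{\mathrm{solv}}$, and none of its roots is expressible by radicals.
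\end{corollary}

\begin{proof}
The derived series of a group between $W'$ and $W$ ends at $W'$, which is transitive on $\Omega$. So it suffices to check that Theorem \ref{main} applies. For fixed $n$ there are finitely many values of $g$. Among the pairs with $m,n\leq N$, only $O(N\log N)$ violate \eqref{range}, and at most $N^2/g_0$ have $g>g_0$.
\end{proof}

\begin{example}
The irreducibility of $G_{2,m,4}$ is left open in \cite[Example 1.8]{G2}. Theorem \ref{main}(a) shows that for every even $m\geq8$ its Galois group is the alternating or symmetric group of degree $6\cdot2^{m-1}$. For $d=n=3$, it shows that the Galois group has index at most $4$ in $\{\pm1\}^D\rtimes S_D$, with $D=4\cdot3^{m-1}$, for all $m\geq6$ with $m\not\equiv1\pmod3$.
\end{example}

For irreducibility alone, the preperiod does not need to grow with the period. Our second result replaces the bound of \cite[Theorem 1.4]{G2} by an absolute constant, and almost always by $1$.

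\begin{theorem}\label{irr}
Let $d$ be a prime and $m\geq2$.
\begin{itemize}
\item[(a)] If $d^{m-1}>10$, then $G_{d,m,n}(c)$ is irreducible over $\Q$ for every $n\geq1$.
\item[(b)] There is an absolute constant $n_0$ such that, for $n\geq n_0$, the polynomial $G_{d,m,n}(c)$ is irreducible over $\Q$ if $(d,m)\neq(2,2)$, and has at most two irreducible factors if $(d,m)=(2,2)$.
\end{itemize}
\end{theorem}

\begin{remark}
These theorems do not answer the two questions completely. For prime $d$, we do not decide Question \ref{q:irr} for $G_{2,2,n}$ or for finitely many other triples. We do not determine the Galois group outside \eqref{range}, and we give no bound for the exceptions in Theorem \ref{main}(b). For general $d$ the answer to Question \ref{q:irr} can be negative: if $\zeta=e^{\pi i/3}$, then $G^\zeta_{6,2,1}(c)=c^5+1-\zeta$ has the root $\zeta^4$.
\end{remark}

Write $d=p^e$. The proofs start from the fact, due to \cite{G1,BEK,G2,BG}, that points of $\Omega$ with the same reduction at $p$ are conjugate. We show that each such cluster of points lies deep inside a large $p$-adic disc on the dynatomic curve. The arithmetic Hodge index theorem then prevents a Galois orbit from filling some of these discs and missing many others. Applying that theorem to Green functions supported on open sets is in the spirit of Bost \cite{Bost}. In Theorem \ref{main}(b) we also play congruences between conjugates against small height, an idea familiar from Amoroso and Dvornicich \cite{AD}. Theorem \ref{main} uses the classification of finite $2$-transitive groups.

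We close with notation. Throughout, $d=p^e$, $M=d^{m-1}$ and
$$R=p^{1/(d-d/p)},\qquad\text{so that}\qquad d\log R=\frac{p\log p}{p-1}\geq\log4.$$
Let $T_n\subset\overline{\F}_p$ be the set of elements $\tau^d-\tau$ with $\tau$ of degree exactly $n$ over $\F_d$. Averages over embeddings $\iota:\overline{\Q}\to\C_p$ are computed on any number field containing the data. We use the standard fact that the critical orbit of a PCF map $f_x$ lies in the complex disc $|z|^{d-1}\leq2$. Points within $1/(3d-3)$ of this disc lie in the disc $|z|^{d-1}\leq3$, on which $|f_c'|\leq3d$.

\section{Proof of Theorem \ref{main}}

We first describe the action of inertia at $p$. We then prove a global inequality, and deduce from it that the Galois group is transitive on pairs. The rest is group theory.

For the first two lemmas, fix an embedding $\iota$ and omit it from the notation. Let $K$ be the maximal unramified extension of $\Q_p(\zeta)$, and let $I$ be its absolute Galois group. Put $\varpi=1-\zeta$ and normalize the valuation by $\val(\varpi)=1$. Brackets denote Teichm\"uller lifts. A \textbf{cluster} is a fiber of the reduction map on $\Omega$. The first lemma is essentially contained in \cite{BEK,G2,BG}; for the derivative, compare \cite{Ep}.

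\begin{lemma}\label{clusters}
Reduction maps $\Omega$ onto $T_n$. Each cluster is a single $I$-orbit, of size $M$ if $n\nmid m-1$ and of size $M-1$ otherwise. The polynomial $Q_n=a_{m+n-1}-\zeta a_{m-1}$ satisfies $\val(Q_n'(x))=1$ for $x\in\Omega$.
\end{lemma}

\begin{proof}
In characteristic $p$ we have $a_j(\tau^d-\tau)=\tau^{d^j}-\tau$. Hence $Q_n\equiv a_n^M\pmod\varpi$, and $a_n$ is separable modulo $p$ with zero set $\bigsqcup_{n'\mid n}T_{n'}$. Let $\alpha\in T_{n'}$ with $n'\mid n$, and lift it to a root $x_0\in K$ of $a_n$.

For $j\geq1$ we have $a_j'\equiv1+da_{j-1}^{d-1}\pmod{d^2}$. At any $x$ reducing to $\alpha$, the values $a_{m+n-2}(x)$ and $a_{m-2}(x)$ have the same reduction. Therefore
$$Q_n'(x)=\varpi a_{m-1}'(x)+\bigl(a_{m+n-1}'(x)-a_{m-1}'(x)\bigr)$$
has valuation $1$. The number $Q_n(x_0)=\varpi a_{m-1}(x_0)$ has valuation $1$ if $n'\nmid m-1$, and is zero otherwise. So the factor of $Q_n(x_0+t)$ whose roots have positive valuation has degree $M$, and it is either an Eisenstein polynomial or $t$ times one.

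The same argument gives $M$ distinct roots of $Q_{n'}$ above $\alpha$, and these are roots of $Q_n$. Thus no point of $\Omega$ lies above $\alpha$ if $n'<n$. If $n'=n$, every root $x$ above $\alpha$ has period $n$, since its reduction does. It lies in $\Omega$ unless $a_{m-1}(x)=0$, which happens exactly when $x=x_0$.
\end{proof}

Let $I_x$ be the stabilizer of $x\in\Omega$. We call $x'\in\Omega$ a \textbf{twin} of $x$ (for the embedding $\iota$) if $I_x$ fixes $x'$.

\begin{lemma}\label{inertia}
Suppose that $m\geq3$ and $n\nmid m-1$.
\begin{itemize}
\item[(a)] Each cluster has the structure of an affine line over $\F_M$, on which $I$ acts as the full group $\mathrm{AGL}_1(\F_M)$. The linear part $\kappa:I\to\F_M^*$ is the same for all clusters.
\item[(b)] Every $I_x$-orbit in $\Omega$ is a twin of $x$ or has at least $M-1$ elements.
\item[(c)] There is a polynomial $F\in\Z[X,Y]$, nonzero modulo $p$ and depending only on $d$ and $g$, such that $\val(F(x,x'))\geq1/d$ whenever $x'$ is a twin of $x$.
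\item[(d)] If $g=1$, all twins of $x$ lie in $\mu x$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $\alpha\in T_n$ fix $\tau$ with $\tau^d-\tau=\alpha$, and put $u=\tau^M-\tau$. Then $u\in\F_{d^n}^*$, because $n\nmid m-1$. For $x\in\Omega$ above $\alpha$, let $s\in K(x)$ be the solution of $s^d-s=x$ that reduces to $\tau$, and put $t=s-[\tau]$. With $x_0$ as above, $\val(t)=\val(x-x_0)=1/M$. Thus $t$ is a uniformizer of $K(x)$. Primed letters will denote the same data for a second point $x'$.

Since $a_j(x)\equiv s^{d^j}-s\pmod p$, we have
$$a_{m+n-2}(x)-a_{m-2}(x)\equiv-t^{M/d},\qquad a_{m-1}(x)\equiv[u]-t\pmod\varpi.$$
By the binomial theorem, the first congruence gives $a_{m+n-1}(x)-a_{m-1}(x)=-t^M$ up to an error of valuation at least $1+1/d$. This difference equals $-\varpi a_{m-1}(x)$. So with $\wp(T)=T^M+\varpi T$ we get
\begin{equation}\label{trinomial}
\val\bigl(\wp(t)-\varpi[u]\bigr)\geq1+1/d.
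\end{equation}

Choose $\theta$ with $\theta^{M-1}=-\varpi$. The roots of $\wp$ are the $\theta[\nu]$ with $\nu\in\F_M$, and their differences have valuation $1/(M-1)<1/d$. Hence $\val(\wp(y))\geq1+1/d$ forces $\val(y-\theta[\nu])\geq1/d$ for some $\nu$. On elements of valuation at least $1/M$, the map $\wp$ is additive modulo $\varpi^2$, and it commutes with multiplication by $[b]$ for $b\in\F_M$. So \eqref{trinomial} shows that
\begin{equation}\label{star}
u'=bu\text{ with }b\in\F_M\quad\Longrightarrow\quad\val\bigl(t'-[b]t-\theta[\nu]\bigr)\geq1/d\ \text{ for some }\nu\in\F_M.
\end{equation}

(a) For $x,x'$ in one cluster, \eqref{star} shows that $(t'-t)/\theta$ reduces to an element $\nu(x',x)$ of $\F_M$. In particular, $\val(x'-x)=\val(t'-t)\geq1/(M-1)$. The sum of these valuations over the $M-1$ points $x'\neq x$ is $\val(Q_n'(x))=1$. So equality always holds, and $\nu(x',x)\neq0$ for $x'\neq x$. Thus $\nu$ is the difference map of an affine line. An element $h\in I$ multiplies it by the reduction $\kappa(h)$ of $h(\theta)/\theta$.

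The degrees of $K(x)$ and $K(\theta)$ over $K$ are $M$ and $M-1$, which are coprime. Hence $\kappa(I_x)=\F_M^*$. A subgroup of $\mathrm{AGL}_1(\F_M)$ with full linear part is either the whole group or a point stabilizer. This proves (b), and it proves (a) because $I$ is transitive on each cluster.

(c) If $x'$ is a twin of $x$, then $t'=\phi(t)$ for a polynomial $\phi$ over the integers of $K$, with $\varpi\mid\phi(0)$. Let $b$ be the reduction of $\phi'(0)$, which is also the reduction of $t'/t$. For $h\in I\setminus I_x$ we get $b=\nu(hx',x')/\nu(hx,x)\in\F_M$. By \eqref{trinomial}, $t^M/\varpi$ reduces to $u$, so $u'=b^Mu=bu$.

Now apply \eqref{star}. No element of $K(x)$ has valuation $1/(M-1)$, so $\nu=0$. Both $b=u'/u$ and $\beta=\tau'-b\tau$ lie in $\F_{d^n}\cap\F_M=\F_{d^g}$, since $\beta^M-\beta=u'-bu=0$. We conclude that $\val(s'-[b]s-[\beta])\geq1/d$. It suffices to take for $F$ a lift of a nonzero polynomial over $\F_p$ that vanishes on the finitely many curves
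$$s\longmapsto\bigl(s^d-s,\ (bs+\beta)^d-(bs+\beta)\bigr),\qquad b,\beta\in\F_{d^g}.$$

(d) If $g=1$, then $b\in\F_d^*$ and $\beta\in\F_d$, so $\alpha'=b\alpha$. Thus $x'$ and $[b]x$ are twins of $x$ in the same cluster. They are equal, since $I_x$ fixes at most one point of a cluster.
\end{proof}

Let $X$ be the smooth projective model of the curve of pairs $(c,z)$ such that $z$ has exact period $n$ under $f_c$. It is geometrically irreducible, by Bousch \cite{Bou} for $d=2$ and by Lau--Schleicher \cite{LS} and Morton \cite{Mor} in general. By M\"obius inversion, the degree of the function $c$ on $X$ is the number of elements of degree $n$ over $\F_d$, namely $\delta=d|T_n|$.

A \textbf{marked point} is a point $(x,a_i(x))$ of $X$, where $x$ is a Misiurewicz point of type $(m,n)$ and $i\geq m$. The multiplier of any cycle of $f_x$ is divisible by $d$, and so differs from $1$. Hence $c-x$ is a local parameter at every point of $X$ above $x$.

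\begin{lemma}\label{discs}
For $\alpha\in T_n$, let $U_\alpha$ be the part of the curve $f_c^n(z)=z$ over $\C_p$ on which $|z|<R$ and $f_c(z)-z$ reduces to $\alpha$. Then $z$ maps $U_\alpha$ isomorphically onto the open disc of radius $R$. A marked point $(x,a_i(x))$ lies in $U_\alpha$ for $\alpha=\bar x^{d^i}$, where $\bar x$ is the reduction of $x$.
\end{lemma}

\begin{proof}
Use $z$ and $y=f_c(z)-z$ as coordinates on the plane. The polynomials $w_k=f_c^k(z)-z$ satisfy $w_1=y$ and
$$w_{k+1}=y+w_k^d+\sum_{0<i<d}\binom di z^{d-i}w_k^i.$$
If $p^l$ exactly divides $\binom di$, then $i\geq d/p^l$, so $d-i\leq l(d-d/p)$. Hence each coefficient $\binom di z^{d-i}$ has norm less than $1$ on a disc $|z|\leq R'<R$. Over the ring of analytic functions bounded by $1$ on that disc, $w_n$ is therefore a monic polynomial in $y$ that reduces to the separable polynomial $y+y^d+\dots+y^{d^{n-1}}$. By Hensel's lemma, it has exactly one root $y_\alpha(z)$ reducing to $\alpha$, and $U_\alpha$ is the graph of this root. The last statement follows from $a_{i+1}-a_i\equiv c^{d^i}\pmod p$.
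\end{proof}

Each $U_\alpha$ is smooth and connected and contains a marked point, so it is an open disc in $X$. To exploit these discs we use the following form of the Faltings--Hriljac theorem.

\begin{theorem}[{\cite[Theorem 1.3]{YZ}}]\label{hodge}
An integrable adelic line bundle of degree $0$ on a smooth, projective, geometrically connected curve over a number field has nonpositive arithmetic self-intersection.
\end{theorem}

\begin{proposition}\label{key}
Let $\cP$ be a set of marked points, and let $N_\alpha(\iota)$ be the number of points of $\iota(\cP)$ in $U_\alpha$. For an integer $j\geq2$, put $\varepsilon=2d^{1-j}/(d-1)$ and $\Lambda=(n+j)\log(3d)$. Then
\begin{equation}\label{ineq}
\avg_\iota\sum_{\alpha\in T_n}N_\alpha(\iota)^2\leq(1+\varepsilon)\frac{|\cP|^2}{|T_n|}+\frac{\Lambda}{\log R}\,|\cP|.
\end{equation}
\end{proposition}

\begin{proof}
We work over a number field $L$ over which all points of $\cP$ are defined. Absolute values extend the usual ones on $\Q$, and sums over places carry the weights $[L_v:\Q_v]/[L:\Q]$. We describe a metric on the line bundle of a divisor by its Green functions $-\log\|1\|_v$, on the Berkovich curve when $v$ is finite.

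\emph{A reference divisor.} Give the divisor $\infty$ on the $c$-line the Green functions
$$\psi_v(c)=\begin{cases}\lim_{i\to\infty}d^{1-i}\log^+|a_i(c)|_v&\text{if }v\mid\infty,\\ \log^+(|c|_v/R^d)&\text{if }v\mid p,\\ \log^+|c|_v&\text{otherwise.}\end{cases}$$
The first is the Green function of the Multibrot set, and equals $\log|c|_v+o(1)$ at infinity. This metric is semipositive, its self-intersection is $-d\log R$, and every $\psi_v$ vanishes at Misiurewicz points. Let $\overline E$ be its pullback to $X$. Then $\deg E=\delta$ and $\overline E^2=-\delta d\log R$.

\emph{Metrics for the marked points.} Let $P=(x,\xi_0)\in\cP$. Put $\xi_k=f_x^k(\xi_0)$, and let $\lambda$ be the multiplier of this cycle. In terms of the functions $z_k=f_c^k(z)$ on $X$, define
$$h_P=\prod_{k=0}^{n-1}\frac{z_k^d-\xi_k^d}{z_k-\xi_k}-1,\qquad\phi_P=\frac{h_P}{c-x}.$$
The function $h_P$ is a polynomial in the $z_k$ with integral coefficients, and $h_P(P)=\lambda-1$. At the other points above $x$ the product telescopes, and $h_P$ vanishes. So the only pole of $\phi_P$ with $c\neq\infty$ is a simple pole at $P$. Put $r=(3d)^{-j}$ and define
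$$\psi_{P,v}=\begin{cases}\log^+\bigl(r(3d)^{-n}|\phi_P|_v\bigr)\ \text{ on }|c-x|_v<r&\text{if }v\mid\infty,\\ \log\bigl(R/|z-\xi_0|_v\bigr)\ \text{ on the disc }U_\alpha\ni P&\text{if }v\mid p,\\ \log^+|\phi_P|_v\ \text{ on }|c-x|_v<1&\text{otherwise,}\end{cases}$$
with $\psi_{P,v}=0$ outside the indicated open set.

Each of these functions tends to $0$ at the boundary of its open set. This is clear in the second case, and in the third it holds because $|h_P|_v\leq1$ there. In the first case, $|c-x|\leq r$ gives $|c|^{d-1}\leq5/2$. Periodic points satisfy $|z|\leq\max(|c|,2^{1/(d-1)})$, so $|h_P|\leq(5d/2)^n+1\leq(3d)^n$. Thus every $\psi_{P,v}$ is nonnegative, and is continuous and subharmonic away from $P$. At finite places $v\nmid p$ it equals
$$\log\max(|\phi_P|_v,1,|c|_v^n)-n\log^+|c|_v,$$
so at these places it comes from a single integral model. We obtain a semipositive adelic divisor $\overline P$.

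\emph{Intersection numbers.} If $\overline Z$ is semipositive with Green functions $\psi_{Z,v}$, the induction formula for intersection numbers \cite{CLT} reads
$$\overline P\cdot\overline Z=\sum_v\Bigl(\psi_{Z,v}(P)+\int\psi_{P,v}\,c_1(\overline Z)_v\Bigr).$$
The integrals are nonnegative. When $\overline Z=\overline P$, the first term means the limit at $P$ of $\psi_{P,v}+\log|c-x|_v$. In our three cases this limit is, respectively,
\begin{equation}\label{limits}
\log|\lambda-1|_v-\Lambda,\qquad\log|\lambda-1|_v+\log R,\qquad\log|\lambda-1|_v.
\end{equation}
For the second, note that $dc/dz=(1-\lambda)/\partial_cf_c^n(z)$ at $P$, and that the denominator is $1$ modulo $p$. The product formula now gives $\overline P^2\geq\log R-\Lambda$.

For $P'\neq P$, all terms of $\overline P\cdot\overline{P'}$ are nonnegative. If $v\mid p$ and the two points lie in the same $U_\alpha$, then $\psi_{P',v}(P)\geq\log R$, since their $z$-coordinates are integral. Therefore
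\begin{equation}\label{PP}
\Bigl(\sum_{P\in\cP}\overline P\Bigr)^2\geq\log R\cdot\avg_\iota\sum_\alpha N_\alpha(\iota)^2-\Lambda|\cP|.
\end{equation}

Next we bound $\overline P\cdot\overline E$. At a finite place, $c_1(\overline E)_v$ is supported above the Gauss point of the disc $|c|_v\leq1$, or of $|c|_v\leq R^d$ if $v\mid p$. The function $\psi_{P,v}$ vanishes there; for $v\mid p$ this is because $|c|_v<R^d$ on $U_\alpha$.

Let $v\mid\infty$. By the maximum principle, the sum of $\psi_{P,v}$ over the fiber above $c$ is at most $\log^+(r/|c-x|)$. By Jensen's formula, $\int\psi_{P,v}\,c_1(\overline E)_v$ is then at most the mean of $\psi_v$ on the circle $|c-x|=r$. On this circle, induction on $i\leq j$ gives
$$|a_i(c)-a_i(x)|\leq r\,\frac{(3d)^i-1}{3d-1}<\frac1{3d-3},$$
and hence $|a_i(c)|^{d-1}\leq3$. The numbers $t_i=\max(|a_i(c)|,3^{1/(d-1)})$ satisfy $t_{i+1}\leq\frac43t_i^d$ for all $i\geq1$. It follows that $\psi_v(c)\leq d^{1-j}(\log4)/(d-1)$. Thus
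\begin{equation}\label{PE}
2\,\overline P\cdot\overline E\leq\varepsilon\log4\leq\varepsilon\,d\log R.
\end{equation}

Apply Theorem \ref{hodge} to $\delta\sum_P\overline P-|\cP|\,\overline E$. By \eqref{PP} and \eqref{PE},
$$\log R\cdot\avg_\iota\sum_\alpha N_\alpha(\iota)^2\leq\Lambda|\cP|+(1+\varepsilon)\frac{|\cP|^2}{\delta}\,d\log R.$$
Since $\delta=d|T_n|$, this is \eqref{ineq}.
\end{proof}

When $g>1$, we also need to know that twins are rare.

\begin{lemma}\label{rare}
Fix $d$, a polynomial $F\in\Z[X,Y]$ that is nonzero modulo $p$, and $\eta<1$. For only finitely many types $(m,n)$ are there Misiurewicz points $x,x'$ of type $(m,n)$ such that $x'\notin\mu x$ and $|F(\iota x,\iota x')|_p\leq\eta$ for at least a tenth of the embeddings $\iota$.
\end{lemma}

\begin{proof}
Suppose that there is a sequence of such pairs with distinct types. Ghioca, Krieger, Nguyen and Ye \cite{GKNY} proved that an irreducible plane curve containing infinitely many pairs of PCF parameters is a horizontal line, a vertical line, or a line $Y=\omega X$ with $\omega\in\mu$. So every curve contains only finitely many terms of our sequence.

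Give $\mathcal O(1)$ on $\PP^1$ the metric defined by the Multibrot Green function at infinity and by $\log^+|c|_v$ at all finite places. For the resulting semipositive metric on $\mathcal O(1,1)$, both $\PP^1\times\PP^1$ and our pairs have height $0$. Yuan's theorem \cite[Theorem 3.1]{Yuan} says that the Galois orbits of a generic sequence whose heights tend to that of the variety equidistribute, at every place, to the normalized curvature measure. At $p$ this is the Dirac mass at the Gauss point, where $|F|_p=1$. Our pairs are integral, so the average of $|F(\iota x,\iota x')|_p$ tends to $1$. But this average is at most $(9+\eta)/10$.
\end{proof}

For the rest of this section we assume \eqref{range}. It implies $m\geq3$, $d^{m-2}>37$ and $M>100$. Let $\widetilde\Gamma\leq W$ be the Galois group of $G^\zeta_{d,m,n}$ over $\Q(\zeta,\mu)$, and let $\Gamma$ be its image in $S_D$. Since $\mu\subset K$, the group $I$ acts on $\Omega$ through $\widetilde\Gamma$, for every $\iota$.

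\begin{proposition}\label{pairs}
If $g=1$, then $\widetilde\Gamma$ is transitive on the pairs $(x,x')\in\Omega^2$ with $x'\notin\mu x$. For fixed $d$ and $g$, the same holds for all but finitely many types satisfying \eqref{range}.
\end{proposition}

\begin{proof}
It suffices to show that, for every $x$, the stabilizer $\widetilde\Gamma_x$ is transitive on $\Omega\setminus\mu x$. If it is not, it has an orbit $O\subset\Omega\setminus\mu x$ with $|O|\leq|\Omega|/2=M|T_n|/2$. Apply Proposition \ref{key} to $\cP=\{(x',a_m(x')):x'\in O\}$ with $j=4$. Then $\varepsilon\leq1/4$, and \eqref{range} gives
$$M\log R\geq d^{m-2}\log4\geq4\Lambda.$$
So the right side of \eqref{ineq} is at most $(\frac58+\frac14)M|O|$.

For each $\iota$, the set $O$ is a union of $I_x$-orbits. By Lemma \ref{inertia}(b), a point of $O$ that is not a twin of $x$ lies in a cluster containing at least $M-1$ points of $O$. By Lemma \ref{discs}, the corresponding points of $\cP$ lie in one disc $U_\alpha$. Let $\sigma$ be the proportion of twins of $x$ in $O$, averaged over $\iota$. The left side of \eqref{ineq} is at least $(M-1)(1-\sigma)|O|$. Hence $(1-1/M)(1-\sigma)\leq7/8$, and so $\sigma>1/10$.

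If $g=1$, this contradicts Lemma \ref{inertia}(d). In general, some $x'\in O$ is a twin of $x$ for more than a tenth of the embeddings. For those embeddings, Lemma \ref{inertia}(c) gives $|F(\iota x,\iota x')|_p\leq p^{-1/d^2}$. By Lemma \ref{rare}, this happens for only finitely many types.
\end{proof}

\begin{lemma}\label{groups}
If $\Gamma$ is $2$-transitive, then it contains $A_D$.
\end{lemma}

\begin{proof}
The group $\mu$ permutes the clusters freely. So $\Omega/\mu$ is a union of $D_0=|T_n|/(d-1)$ affine lines as in Lemma \ref{inertia}(a), and $D=MD_0$. Let $\gamma\in\Gamma$ come from an element of $I$ whose linear part generates $\F_M^*$. Then $\gamma$ has order $M-1$ and exactly $D_0$ fixed points. The elements of $I$ with trivial linear part act through a nonzero group of translations in $\F_M^{D_0}$, on which conjugation by $\gamma$ is multiplication by $\kappa(\gamma)$. Thus this group is an $\F_M$-subspace. Let $V\leq\Gamma$ be a line in it.

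We claim that $D_0\geq3$ and that $D_0$ is not a power of $p$. For $n=3$ we have $D_0=d+1$. For $n\geq4$ we have
$$d(d-1)D_0=\delta>d^n-2d^{n/2}\geq d^{n/2+1}.$$
By the M\"obius formula for $\delta$, its $p$-part is $d^{n/\mathrm{rad}(n)}\leq d^{n/2}$. The claim follows. So $D>300$, and $D$ is not a prime power.

Suppose that $\Gamma\not\supset A_D$. The classification of $2$-transitive groups \cite[\S\S7.3--7.4]{Cam} leaves the following possibilities.
\begin{itemize}
\item[(i)] $\Gamma=\mathrm{Sp}_{2k}(2)$, acting on the $2^{k-1}(2^k\pm1)$ quadratic forms of one type with a given polarization.
\item[(ii)] The socle of $\Gamma$ is $\mathrm{PSL}_k(q)$, $\mathrm{PSU}_3(q)$, $\mathrm{Sz}(q)$ or ${}^2G_2(q)$, and $D$ is $(q^k-1)/(q-1)$, $q^3+1$, $q^2+1$ or $q^3+1$, respectively.
\end{itemize}

Consider (i) with $p=2$. Since $\gamma$ has odd order, its fixed space is nondegenerate, say of dimension $2l$, and the orthogonal complement carries exactly one invariant quadratic form with the given polarization. Counting fixed forms gives $D_0=2^{l-1}(2^l\pm1)$, with $l\geq1$. Then $D=MD_0$ gives $2^{k-l}=M>100$ and $2^k\pm1=2^l\pm1$, which is impossible for every choice of signs.

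In (ii) we have $p\nmid q$, because $p\mid D$. So in all remaining cases $\Gamma$ embeds in a group $\mathrm{P\Gamma L}_r(q')$ with $p\nmid q'$, where $r$ is $2k$, $k$, $3$, $4$ or $7$. As $D\leq d^{m+n-2}$, condition \eqref{range} gives
$$r\leq7+\log_2d^{m-2}+n\log_2d<d^{m-2}\leq M/p.$$
We show that, on the contrary, $r\geq M/p$.

Since $V=[V,\gamma]$, we have $V\leq\mathrm{PGL}_r(q')$. The element $\gamma_1=\gamma^{p-1}$ lifts to a semilinear automorphism of $\overline{\F}_{q'}^{\,r}$ whose field automorphism fixes the $p$th roots of unity. Write $M=p^a$, where $a\geq2$. Then $\gamma_1$ acts on $V$ as a scalar $b$ of order $M_1=1+p+\dots+p^{a-1}$, and $\F_p(b)=\F_M$. Commutators of lifts define a $\gamma_1$-invariant pairing on $V$ with values in the $p$th roots of unity.

If the pairing is nontrivial, taking determinants shows that $p\mid r$. Moreover, the irreducible $\F_p[\gamma_1]$-module $V$ is then self-dual, so $b^{-1}=b^{p^i}$ for some $0\leq i<a$. Thus $M_1\mid p^i+1$, which forces $a=2$. Hence $r\geq p=M/p$.

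If the pairing is trivial, $V$ lifts to a diagonalizable linear representation, in which at least two characters occur. Conjugation by the lift of $\gamma_1$ changes this representation by the automorphism $b$ of $V$ and a twist by a character. So the set of characters that occur is stable under an affine map of the dual line of $V$ with linear part $b^{-1}$. Such a map has one fixed point, and its other orbits have length $M_1$. Hence $r\geq M_1>M/p$.
\end{proof}

It remains to pass from $\Gamma$ to $\widetilde\Gamma$.

\begin{proof}[Proof of Theorem \ref{main}]
Assume that the conclusion of Proposition \ref{pairs} holds. Then $\Gamma\supset A_D$ by Lemma \ref{groups}. Choose representatives $x_1,\dots,x_D$ of $\Omega/\mu$, and write $\mu^D$ additively as $(\Z/(d-1))^D$, with basis $e_1,\dots,e_D$. The subgroup $N=\widetilde\Gamma\cap\mu^D$ is stable under $A_D$. Let $J=\{\beta:\beta(e_1-e_2)\in N\}$. For $b=(b_i)\in N$, put $b'=b-(1\,2\,3)b$. Then
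$$b'-(3\,4\,5)b'=(b_3-b_2)(e_3-e_4)\in N.$$
Hence $J$ contains all the differences $b_i-b_j$ with $b\in N$.

Suppose that $J\neq\Z/(d-1)$. Then $J$ consists of multiples of some prime $\ell\mid d-1$. On the subgroup of $\widetilde\Gamma$ preserving both $\mu x_i$ and $\mu x_j$, where $i\neq j$, consider the character
$$\chi_{ij}(h)=\frac{h(x_i/x_j)}{x_i/x_j}\in\mu/\mu^\ell.$$
It is surjective by Proposition \ref{pairs}. It is trivial on $N$, so it factors through $A_{D-2}$ or $S_{D-2}$. This forces $\ell=2$ and $\Gamma=S_D$, with each $\chi_{ij}$ equal to the sign. But then the identity $\chi_{12}\chi_{23}=\chi_{13}$ fails at an element above the transposition $(4\,5)$.

So $J=\Z/(d-1)$, and $N$ contains the subgroup $N_0$ of vectors with sum zero. The image of $\widetilde\Gamma$ in $W/N_0=\mu\times S_D$ has commutator subgroup $A_D$. Therefore $\widetilde\Gamma\supset N_0\rtimes A_D=W'$.
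\end{proof}

\section{Proof of Theorem \ref{irr}}

Over $\Q$ we can use Frobenius as well as inertia. This lets us put all $n$ points of each postcritical cycle into Proposition \ref{key}, and gains a factor $n$. For the smallest preperiods we also need a better value of $\Lambda$, which we derive first. In this section $n\geq2$ unless stated otherwise, and $C$ denotes positive constants that depend only on $d$.

Let $x$ be a Misiurewicz point with postcritical cycle $(\xi_k)_{k\in\Z/n}$. The $\xi_k$ are distinct nonzero algebraic integers. For $J\subset\Z/n$, put $S_J=\sum_{k\in J}\log|\xi_k|$. Let $S$ be the maximum of $|S_J|$ over the cyclic intervals $J$, including the empty set and $\Z/n$. These are functions of the complex embedding of $\Q(x)$.

\begin{lemma}\label{birkhoff}
The mean of $S$ over the complex embeddings of $\Q(x)$ is at most $Cn^{3/4}\log n$.
\end{lemma}

\begin{proof}
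Let $l=\lceil\log_d2n\rceil$ and $\eta=(3d)^{-l}$. If $z$ is within $\eta$ of $0$ or of some $\xi_k$, then $|f_x^i(z)|^{d-1}\leq3$ for $i<l$. The products $\prod_{i<l}f_x^i(z)^{j_i}$ with $0\leq j_i<d$ give a monic polynomial of each degree less than $2n$, bounded by $3^l$ at such points. By Hadamard's inequality, the Vandermonde determinant of at most $2n$ such points has absolute value at most $\exp(Cn\log n)$.

Apply this to the $\xi_k$ with $k\in J$, together with $\lceil\sqrt n\,\rceil$ equally spaced points on the circle $|z|=\eta$. Take logarithms, and average over rotations of the circle. With $V_J=\sum\log|\xi_k-\xi_{k'}|$, summed over the unordered pairs in $J$, we get
$$\lceil\sqrt n\,\rceil\,S_J\leq Cn\log n-V_J.$$
By the same Vandermonde bound, we may take $C$ so large that the right side is nonnegative. The mean of $V_J$ is nonnegative, because the norm of a nonzero algebraic integer has absolute value at least $1$. Hence $\max(S_J,0)$ has mean at most $C\sqrt n\log n$.

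Cut $\Z/n$ into $O(n^{1/4})$ intervals of length at most $n^{3/4}$. Every cyclic interval consists of some of these and at most $2n^{3/4}$ further indices. So the maximum $S^*$ of $S_J$ over the cyclic intervals has mean at most $Cn^{3/4}\log n$. The complement of a cyclic interval is a cyclic interval, so $S\leq2S^*-S_{\Z/n}$. Finally, the mean of $S_{\Z/n}$ is nonnegative, again by integrality.
\end{proof}

\begin{proposition}\label{sharp}
Inequality \eqref{ineq} also holds with $\varepsilon=1/4$ and $\Lambda=n\log d+Cn^{3/4}\log n$.
\end{proposition}

\begin{proof}
We follow the proof of Proposition \ref{key} with $j=4$, and change only the archimedean functions $\psi_{P,v}$. Fix $P$ and $v\mid\infty$, and put $B=e^{(d-1)S}$. By Lemma \ref{birkhoff}, it suffices to make the first limit in \eqref{limits} at least
\begin{equation}\label{goal}
\log|\lambda-1|-n\log d-C\log(nB),
\end{equation}
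while keeping \eqref{PE}. Put $b_k=d\xi_k^{d-1}$. The product of the $|b_k|$ over a cyclic interval is at least $1/B$, and $d^n/B\leq|\lambda|\leq Bd^n$. If $|\lambda|<2$, then $nB>d^n$, and the original function already satisfies \eqref{goal}.

Suppose that $|\lambda|\geq2$. Consider the map $(z_k)\mapsto(z_{k+1}-z_k^d)$ of $\C^{\Z/n}$, with the maximum norm. It sends $(\xi_k)$ to $(x,\dots,x)$, and its second derivative is bounded by $C$ within distance $1$ of $(\xi_k)$. The linearized system $y_{k+1}-b_ky_k=w_k$ has the solution
$$y_k=-\frac1{1-1/\lambda}\sum_{i=k}^{k+n-1}\frac{w_i}{b_k\cdots b_i}.$$
So the inverse of the derivative has norm at most $2nB$. By the quantitative inverse function theorem, the cycle continues holomorphically over the disc $|c-x|<r'$, where $r'=1/(Cn^2B^2)$. We take $C$ so large that $r'\leq(3d)^{-4}$.

Let $\psi_{P,v}=\log(r'/|c-x|)$ on the resulting disc around $P$ in $X(\C)$, and $\psi_{P,v}=0$ elsewhere. The proof of \eqref{PE} is unchanged. The limit in \eqref{limits} becomes $\log r'$, which is at least \eqref{goal} since $|\lambda-1|\leq2Bd^n$.
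\end{proof}

\begin{proof}[Proof of Theorem \ref{irr}]
Let $M^*=M-1$ if $n\mid m-1$, and $M^*=M$ otherwise. Fix $\iota$. Since $d$ is prime, the inertia group of $\Q_d$ permutes the roots of unity $\zeta\neq1$ transitively. By Lemma \ref{clusters}, the roots of $G_{d,m,n}$ above each $\alpha\in T_n$ therefore form one orbit of this group, of size $(d-1)M^*$. So the set $A$ of roots of an irreducible factor over $\Q$ is the full preimage of a subset of $T_n$, and this subset is stable under $\alpha\mapsto\alpha^d$. This recovers the bound of \cite{G2}. It settles the cases $n=1$, and $d=2$ with $n\leq3$, in which $T_n$ is a single Frobenius orbit. We exclude these cases from now on.

Choose a factor of least degree, and put $\rho=|A|/\deg G_{d,m,n}$. Let $\cP$ consist of all $n|A|$ marked points above $A$. By Lemma \ref{discs} and the stability under Frobenius, each $N_\alpha(\iota)$ is either $0$ or $n(d-1)M^*$. Moreover, $|\cP|/|T_n|=\rho\,n(d-1)M^*$ and $(d-1)\log R=\log d$. So \eqref{ineq} becomes
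\begin{equation}\label{final}
\bigl(1-(1+\varepsilon)\rho\bigr)M^*\leq\frac{\Lambda}{n\log d}.
\end{equation}

(a) Suppose that $G_{d,m,n}$ is reducible, so that $\rho\leq1/2$. For odd $d$, take $j=2$ in Proposition \ref{key}. Then $\varepsilon\leq1/3$, and \eqref{final} gives $M^*\leq6\log(3d)/\log d$. This bound is at most $12$, and is less than $9$ for $d\geq11$. But $d^{m-1}>10$ implies $M^*\geq24$ for $d\leq7$, and $M^*\geq10$ for $d\geq11$. For $d=2$, take $j=4$. As $n\geq4$, we get $M^*\leq\frac{16}3\log_26<14$, whereas $M^*\geq15$. Each case is a contradiction.

(b) By (a), only the finitely many pairs $(d,m)$ with $d^{m-1}\leq10$ remain. For $n\geq m$ we have $M^*=M$. By Proposition \ref{sharp}, \eqref{final} gives
$$\bigl(1-\tfrac54\rho\bigr)M\leq1+Cn^{-1/4}\log n.$$
If $M\geq3$ and there are at least two irreducible factors, the left side is at least $9/8$. If $M=2$, that is $(d,m)=(2,2)$, and there are at least three, it is at least $7/6$. Both are impossible for large $n$.
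\end{proof}

\end{document}
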